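# Global weak solutions and asymptotic stability of compactons for the K(m,n) equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Rosenau–Hyman equations with dispersive term $(|u|^{n-1}u)_{xxx}$, $n>1$. For $1<m<3n+2$ we construct global weak solutions, satisfying a local energy inequality, for all data in $L^{n+1}(\mathbb R)$. For $(n+1)/2<m<3n+2$ we prove that compactons are local attractors: every such solution starting near a compacton converges exponentially, in a weighted distance, to a nearby compacton. The perturbation need not be smooth, have a sign, or preserve the support. We also show that nonnegativity can be lost arbitrarily close to a compacton.

## 1. Introduction

The equations $K(m,n)$, namely $u_t+(u^m)_x+(u^n)_{xxx}=0$, have compactly supported travelling waves called compactons [1]. Zilburg and Rosenau [2] proved that smooth, nonnegative, compactly supported solutions lose regularity in finite time. They noted that existence for such data is completely open, and suggested that compactons are attractors of the dynamics. We address both questions for

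$$u_t+F(u)_x+\Phi(u)_{xxx}=0,\qquad \Phi(u)=|u|^{n-1}u,\qquad F(u)=|u|^m\ \text{ or }\ |u|^{m-1}u, \tag{1.1}$$

with $x\in\mathbb R$ and real $m,n>1$. For integer $m$ and odd $n$ this includes $K(m,n)$ exactly. For other $n$ it is the "absolute" form of $K(m,n)$ (see [12, 13]), which has the same nonnegative solutions and the same positive compactons. Theorem 3 shows that one cannot work with nonnegative solutions alone.

### Previous results

* **Ill-posedness.** Ambrose, Simpson, Wright and Yang [3] gave numerical evidence that $K(2,2)$ is ill-posed in $H^2$. Jeong and Oh [4] proved that $K(m,2)$ has smooth data with no smooth local solution.
* **Existence for related models.** Ambrose and Wright [5] constructed global weak solutions for a different compacton equation. Germain, Harrop-Griffiths and Marzuola [6] proved local existence for a Hamiltonian variant of $K(3,3)$, in a class that excludes compactons. They asked whether solutions exist for all data near a compacton.
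* **Weak solutions of $K(m,n)$.** Compactons are distributional solutions [7]. Limits of suitable numerical schemes are weak solutions, provided the schemes converge [8].
* **Stability.** There are formal arguments [9], and variational, linear and spectral results for the Hamiltonian variant [10, 11]. See [12] for a recent account of the structure and numerics of $K(n,n)$.

To my knowledge, neither global existence for general data nor nonlinear stability of compactons was known for any $K(m,n)$ with $m,n>1$.

### New results

Put $w=\Phi(u)$, $E(s)=|s|^{n+1}/(n+1)$ and $\Psi(s)=\int_0^s\Phi F'$. Let $\mathcal W$ be the set of bounded $\varphi\in C^2(\mathbb R)$ with $\varphi(-\infty)=0$, $\varphi'>0$ and $\sup|\varphi''|/\varphi'<\infty$.

**Definition.** A weakly continuous $u:[0,\infty)\to L^{n+1}(\mathbb R)$ is a *dissipative solution* if the following hold.

1. For every $T$, $\sup_J\int_0^T\!\int_Jw_x^2<\infty$, where $J$ ranges over unit intervals, and (1.1) holds in distributions.
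2. There is a set $\mathcal G\subset[0,\infty)$ of full measure, containing $0$, such that for $s\in\mathcal G$, $t>s$ and $\varphi\in\mathcal W$,

$$\int\varphi E(u(t))\le\int\varphi E(u(s))+\int_s^t\!\!\int\Big[\varphi'\Psi(u)-\tfrac32\varphi'w_x^2-\varphi''ww_x\Big]. \tag{1.2}$$

Smooth decaying solutions satisfy (1.2) with equality.

**Theorem 1 (global existence).** *Let $n>1$ and $1<m<3n+2$. For every $u_0\in L^{n+1}(\mathbb R)$ there is a dissipative solution with $u(0)=u_0$.*

The compacton $U$ of speed $1$ is even, positive on an interval $I=(-\ell,\ell)$, decreasing on $(0,\ell)$, and zero outside $I$. With $W=U^n$, it satisfies on $I$

$$W''=U-U^m,\qquad U'^2=\frac2n\Big(\frac{U^{3-n}}{n+1}-\frac{U^{m-n+2}}{m+n}\Big). \tag{1.3}$$

Let $\beta=(m-n)/2$ and $b=\beta/(m-1)$. The scaling $u\mapsto\lambda^{1/(m-1)}u(\lambda^{1+b}t,\lambda^bx)$ preserves dissipative solutions and produces the compacton $U_\lambda$ of speed $\lambda$. It preserves $\int E(u)$ exactly when $m=3n+2$, so Theorem 1 covers the whole subcritical range.

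Fix $\alpha>0$. With $\Theta(s)=|s|^{(n-1)/2}s$ and $\varrho(s)=\min(|s|,|s|^{1/2})$, define

$$\operatorname{dist}_\xi(v,\tilde v)^2=\int e^{\alpha(x-\xi)}\Big[\big(\Theta(v)-\Theta(\tilde v)\big)^2+\varrho\Big(\int_x^\infty(v-\tilde v)\Big)^2\Big]dx .$$

This quantity controls $\int e^{\alpha(x-\xi)}|v-\tilde v|^{n+1}$. Since $\varrho$ is subadditive, $\operatorname{dist}_\xi$ satisfies the triangle inequality.

**Theorem 2 (asymptotic stability).** *Let $n>1$, $(n+1)/2<m<3n+2$ and $\alpha>0$. There are $\delta,\nu,C>0$ with the following property. Let $u$ be any dissipative solution whose datum satisfies*

$$\varepsilon:=\operatorname{dist}_0(u_0,U)+\Big|\int E(u_0)-\int E(U)\Big|\le\delta .$$

*Then there is a compacton $V_+(t,x)=U_{\lambda_+}(x-\lambda_+t-\xi_+)$, with $|\lambda_+-1|+|\xi_+|\le C\varepsilon$, such that for all $t\ge0$*

$$\operatorname{dist}_{\lambda_+t+\xi_+}\big(u(t),V_+(t)\big)\le C\varepsilon e^{-\nu t},\qquad \int_{\mathbb R}|u(t)-V_+(t)|^{n+1}\le C\varepsilon .$$

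*In particular, $U(x-t)$ is the only dissipative solution with datum $U$.*

Other speeds follow by scaling. If $u_0$ vanishes on $(R,\infty)$ and $\|u_0-U\|_{n+1}\le1$, Hölder's inequality gives $\varepsilon\le C_R\|u_0-U\|_{n+1}$. For such data, smallness in $L^{n+1}$ is therefore the only hypothesis. The range of exponents contains $m=n$ and $m=n+1$ for every $n>1$.

**Theorem 3 (loss of positivity).** *Let $m,n$ be as in Theorem 2, and let $\psi\in C_c^\infty(I)$ satisfy $\int W\psi=0$ and $\int\psi<0$. For all small $\tau>0$, every dissipative solution with the nonnegative datum $U+\tau\psi$ takes negative values.*

Thus preservation of sign, proved in [2] for strong solutions, fails at the regularity of compactons.

We do not prove uniqueness for general data or persistence of compact support. We do not treat sign-changing solutions with the non-monotone flux $u^n$, $n$ even. The endpoint case $K(2,3)$ is covered by Theorem 1 only.

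### Method

Theorem 1 uses Kato's local smoothing [14], in a discrete form as in [15], and Tadmor's entropy-conservative flux [16]. Theorem 2 uses relative entropy [17] and the exponential weights of Pego and Weinstein [18], together with two new ingredients.

The first is a cancellation. The relative entropy has a production term that is too singular at the edges of the compacton to be estimated. We cancel it using a functional of the primitive of $u-U$, suggested by the nonlocal invariant of $K(n,n)$ (see [12]).

The second is an explicit Darboux-type transformation. It turns the eigenvalue problem into a cyclic first-order system with positive coefficients. A cone argument, in the spirit of Gantmacher–Krein oscillation theory, then excludes unstable eigenvalues.

Below, $\eta>0$ denotes a number that may be chosen arbitrarily small, and $A\approx B$ means $A\lesssim B\lesssim A$.

## 2. A priori bounds and existence

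Put $r=(n+1)/n$ and $\gamma=2r+2$. On a unit interval $J$, the fundamental theorem of calculus applied to $|z|^{1+r/2}$ gives $\sup_J|z|^{r+2}\lesssim\int_J|z|^r\int_J(z^2+z_x^2)$. Hence, for any weight $\rho>0$ with $|\rho'|\le K\rho$,

$$\int\rho|z|^\gamma\le C_K\|z\|_r^{2r}\int\rho\,(z^2+z_x^2). \tag{2.1}$$

In particular, a dissipative solution has $\sup_J\int_0^T\!\int_J|w|^\gamma<\infty$. Now $|w|^r=|u|^{n+1}$ and $|w|^\gamma=|u|^{4n+2}$, while $2n$ and $m+n$ lie strictly between $n+1$ and $4n+2$. So all terms in the definition make sense, and

$$w^2+|u|^{m+n}\le\eta|w|^\gamma+C_\eta E(u). \tag{2.2}$$

**Lemma 4.** *Let $u$ be a dissipative solution.*

*(i) $\int E(u(t))\le\int E(u_0)$ for all $t$.*

*(ii) If $\varphi\in\mathcal W$ and $|\varphi''|\le K\varphi'$, then, with $C=C(K,\|u_0\|_{n+1})$,*

$$\int\varphi E(u(t))+\int_0^t\!\!\int\varphi'w_x^2\le e^{Ct}\int\varphi E(u_0). \tag{2.3}$$

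*(iii) If $\int e^{\alpha x}E(u_0)<\infty$, then (1.2) and (2.3) hold for $\varphi=e^{\alpha x}$, and $e^{\alpha x}(w^2+|w|^\gamma)$ is integrable on each strip $(0,T)\times\mathbb R$.*

*Proof.* The bracket in (1.2) is at most $-\frac54\varphi'w_x^2+C\varphi'(w^2+|u|^{m+n})$.

For (i), take $\varphi=(1+e^{-x-R})^{-1}$ and use (2.2). As $R\to\infty$, $\iint\varphi'|w|^\gamma$ stays bounded and $\iint\varphi'E(u)\to0$. Then let $\eta\to0$.

For (ii), (2.1) and (2.2) give $\int\varphi'(w^2+|u|^{m+n})\le\eta\int\varphi'w_x^2+C_\eta\int\varphi'E(u)$. Since $\varphi'\le K\varphi$, Gronwall's lemma applies.

For (iii), take $\varphi=e^{\alpha x}/(1+\epsilon e^{\alpha x})$, for which $K=\alpha$, and let $\epsilon\to0$. Monotone convergence gives the bounds, and dominated convergence then gives (1.2). ∎

**Proof of Theorem 1.** We use functions that are constant on the cells of a mesh of size $\Delta$. Write $v_\pm=v(\cdot\pm\Delta)$ and $D^\pm v=\pm(v_\pm-v)/\Delta$. Let

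$$G(s)=\int_0^sF\Phi',\qquad \mathcal F(s,s')=\frac{G(s')-G(s)}{\Phi(s')-\Phi(s)},\qquad \mathcal F(s,s)=F(s).$$

The function $\mathcal F$ is positively homogeneous of degree $m$ and $C^1$ away from the origin, hence locally Lipschitz. So

$$u_t+D^-\mathcal F(u,u_+)+D^+D^+D^-w=0,\qquad w=\Phi(u),$$

is a locally Lipschitz ODE in $\ell^{n+1}$. We start it from the cell averages of $u_0$.

Put $v=D^-w$ and let $\varphi\in\mathcal W\cup\{1\}$. Summation by parts gives

$$\int\varphi wD^+D^+v=\int\Big[\tfrac12(D^-\varphi)v^2+\frac{\varphi_-}{2\Delta}(v-v_-)^2+(D^-\varphi)_-vv_-+(D^-D^-\varphi)w_-v\Big].$$

Use $2vv_-=v^2+v_-^2-(v-v_-)^2$, the bound $(D^-\varphi)_-\le\varphi_-/\Delta$, and the identity $\mathcal F\,D^+w=D^+G(u)$. We obtain

$$\frac d{dt}\int\varphi E(u)\le\int\Big[(D^+\varphi)\big(w_+\mathcal F-G(u_+)\big)-\big(D^-\varphi+\tfrac12(D^-\varphi)_-\big)v^2-(D^-D^-\varphi)w_-v\Big]. \tag{2.4}$$

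Taking $\varphi=1$ shows that the solution $u^\Delta$ is global and bounded in $L^{n+1}$.

Inequality (2.1) holds for mesh functions, with $D^-z$ in place of $z_x$ and the same proof. Also $|w_+\mathcal F-G(u_+)|\lesssim|u|^{m+n}+|u_+|^{m+n}$. So (2.3) holds for $u^\Delta$, with $v$ in place of $w_x$, uniformly for small $\Delta$. Using translates of $(1+e^{-x})^{-1}$, we get two facts, both uniform in $\Delta$:

* $\sup_J\int_0^T\!\int_J(v^2+|u^\Delta|^{4n+2})\le C_T$;
* $\sup_{t\le T}\int_R^\infty E(u^\Delta)\to0$ as $R\to\infty$.

Since $|s-s'|^n\lesssim|\Phi(s)-\Phi(s')|$, the bound on $v$ controls spatial translations of $u^\Delta$ in $L^1_{\rm loc}(dt\,dx)$. For each test function $\zeta$, the scheme bounds $\frac d{dt}\int\zeta u^\Delta$ in $L^s(0,T)$ for some $s>1$. By spatial mollification and Arzelà–Ascoli, a subsequence converges in $L^1_{\rm loc}(dt\,dx)$, and weakly in $L^{n+1}$ for every $t$, to a weakly continuous $u$.

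The convergence is then strong in $L^s_{\rm loc}$ for every $s<4n+2$, and $v\rightharpoonup w_x$ in $L^2_{\rm loc}$. This gives condition 1.

Along a further subsequence, $E(u^\Delta(s))\to E(u(s))$ in $L^1_{\rm loc}$ for $s=0$ and almost every $s>0$. For these $s$, the second fact gives $\int\varphi E(u^\Delta(s))\to\int\varphi E(u(s))$ for all $\varphi\in\mathcal W$. Integrate (2.4) over $(s,t)$ and pass to the limit, using $\Phi F-G=\Psi$ and weak lower semicontinuity for the $v^2$ term and the energy at time $t$. The spatial tails are uniformly small, by the first fact and $\sum_j\sup_{[j,j+1]}\varphi'<\infty$. This gives (1.2). ∎

## 3. A relative entropy inequality

From now on we assume

$$\kappa:=m-\frac{n+1}2>0,\qquad \vartheta:=\frac{3n+2-m}2=n+1-\beta>0 .$$

Put $a=nU^{n-1}$, $p=2n/(n-1)>2$ and $d(y)=\ell-|y|$. By (1.3), near $\pm\ell$ in $I$,

$$U\approx d^{p-2},\qquad |U'|\approx U/d,\qquad |U''|\lesssim U/d^2,\qquad W\approx d^p,\qquad a\approx d^2 .$$

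In particular $U\in W^{1,1}(\mathbb R)$, and $W'''=U'-F(U)'\in L^1(\mathbb R)$.

**Proposition 5.** *Let $u$ be a dissipative solution and $V=U_\lambda(x-\lambda t-\xi)$. Put $D(t)=\operatorname{dist}_{\lambda t+\xi}(u(t),V(t))$, $z=\Phi(u)-\Phi(V)$ and $\varphi=e^{\alpha(x-\lambda t-\xi)}$. If $D(0)<\infty$, then*

$$D(t)^2+\int_0^t\!\!\int\varphi(z^2+z_x^2)\le Ce^{Ct}D(0)^2, \tag{3.1}$$

$$D(t)^2\le Ce^{-ct}D(0)^2+C\int_0^te^{-c(t-s)}\int\varphi z^2\,dx\,ds. \tag{3.2}$$

*The constants $c,C>0$ are uniform for $\alpha,\lambda$ in compact subsets of $(0,\infty)$ and bounded $\|u_0\|_{n+1}$.*

*Proof.* By scaling and translation, take $\lambda=1$ and $\xi=0$. We work in the variable $y=x-t$. Differential inequalities are meant in integrated form, starting from times in $\mathcal G$. Set

$$h=u-U,\qquad f=F(u)-F(U),\qquad q=-\int_y^\infty h,\qquad M=|u|+U,$$

$$e=E(u)-E(U)-Wh,\qquad e^*=hz-e,$$

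$$P=U'z-W'h,\qquad R_1=F(U)'z-W'f,\qquad R_2=\Psi(u)-\Psi(U)-Wf .$$

Fix a smooth even function $\Gamma$ with $\Gamma(0)=0$ and $0\le\Gamma''\le1$, such that $\Gamma''=1$ on $[-1,1]$ and $\Gamma''=0$ outside $[-2,2]$. Then $\Gamma'^2\le2\Gamma$, $|\Gamma'|\le2$ and $\Gamma\approx\varrho^2$. Below, $\Gamma$ and its derivatives are evaluated at $q$.

*Step 1: pointwise bounds.* By homogeneity,

$$|z|\approx M^{n-1}|h|,\qquad e\approx e^*\approx M^{n-1}h^2\approx(\Theta(u)-\Theta(U))^2,\qquad |f|\lesssim M^\kappa\sqrt e. \tag{3.3}$$

Thus $N:=\int\varphi(e+\Gamma)\approx D^2$. With $\mathcal E=(M^\kappa+M^{m-1}+M)e$, we claim

$$|R_1|+|R_2|+|h|e^*\lesssim\mathcal E,\qquad |\Gamma'f|\le\tfrac\alpha4\Gamma+C\mathcal E,\qquad \mathcal E\le\eta(e+|z|^\gamma)+C_\eta z^2. \tag{3.4}$$

The bound on $|h|e^*$ is immediate, as is the bound on $R_2=\int_U^u(\Phi(s)-W)F'(s)\,ds$.

On $I$ we have $R_1=U'\big(F'(U)z-\Phi'(U)f\big)$ and $|U'|\lesssim U^{(3-n)/2}$. If $|h|\le U/2$, the terms linear in $h$ cancel, so $|R_1|\lesssim|U'|U^{m+n-3}h^2\lesssim U^\kappa e$. Otherwise $e\approx M^{n+1}$, and $|R_1|\lesssim U^{\kappa+1}M^n+U^{(n+1)/2}M^m\lesssim M^\kappa e$.

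For $\Gamma'f$, use Young's inequality and (3.3) when $M\le1+4\max U$. For larger $M$ we have $e\approx M^{n+1}$, so $|\Gamma'f|\lesssim M^m\lesssim\mathcal E$.

Finally, $\mathcal E=o(e)$ as $M\to0$. As $M\to\infty$, $\mathcal E=o(|z|^\gamma)$, because $\kappa$, $m-1$ and $1$ are less than $3n+1$. For intermediate $M$ we have $e\approx z^2$. This proves (3.4).

*Step 2: the entropy.* Let $B(v)=\int\varphi\big(\frac{\alpha^3}2|v|^2-\frac{3\alpha}2|v_y|^2\big)$. By Lemma 4(iii), and by testing the equation with $\varphi W$,

$$\frac d{dt}\int\varphi E(u)\le B(w)+\alpha\int\varphi\big(\Psi(u)-E(u)\big),$$

$$\frac d{dt}\int\varphi Wu=\int\big[(\varphi W)'(F(u)-u)+(\varphi W)'''w\big].$$

This test function is allowed because $W'''\in L^1$ and $w\in L^2_tL^\infty_y$ locally. Both right sides vanish for $u=U$. Moreover,

$$B(w)-B(W)=B(z)+\int\big[(\varphi W)'''-\varphi W'''\big]z .$$

Subtracting, and using $W'''=U'-F(U)'$, gives

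$$\frac d{dt}\int\varphi e\le B(z)+\int\varphi\,(-\alpha e-P+R_1+\alpha R_2). \tag{3.5}$$

*Step 3: the primitive.* By Lemma 4(iii), $h$, $f$ and $z$ are integrable near $y=+\infty$, locally in time. So $q_t=q_y-f-z_{yy}$.

We have $e^*=(|w|^r-W^r)/r-Uz$. Differentiating gives the key identity

$$hz_y=\partial_ye^*+P .$$

For a test function $\zeta(y)$ it follows that

$$\frac d{dt}\int\zeta\Gamma=\int\Big[\zeta'\big(\Gamma'z_y-\Gamma-\Gamma''e^*\big)+\zeta\big(\Gamma''P-\Gamma'f-\Gamma'''he^*\big)\Big]. \tag{3.6}$$

The chain rule here is justified by mollifying in $y$, since $q$ is continuous and $h,z_y\in L^2_{\rm loc}$.

As $|q|\lesssim1+|y|$ on bounded time intervals, (3.6) extends to $\zeta=\varphi/(1+e^{2\alpha(y-R)})$. This weight satisfies $\zeta\le\varphi$ and $|\zeta'|\le\alpha\zeta$. By (3.4) and Lemma 4(iii), the right side is at most $C\int\zeta\Gamma$ plus a locally integrable function of $t$ independent of $R$. Gronwall's lemma bounds $\int\zeta\Gamma$ uniformly in $R$. Letting $R\to\infty$ gives (3.6) for $\zeta=\varphi$.

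*Step 4: cancellation.* Add (3.5) and (3.6). Use (3.4), together with $\Gamma''e^*\ge0$ and $\Gamma'z_y\le z_y^2+\Gamma/2$, to get

$$N'\le\int\varphi\Big[\frac{\alpha^3}2z^2-\frac\alpha2z_y^2-\alpha e-\frac\alpha4\Gamma+C\mathcal E\Big]+\int\varphi(\Gamma''-1)P .$$

The last integral vanishes unless $\sup_I|q|>1$. In that case $N\gtrsim1$, by Hölder's inequality and $|h|^{n+1}\lesssim e$. Since $|P|\lesssim|U'||z|$ and $U'\in L^1$, the integral is always at most

$$CN^{1/2}\|z\|_{L^\infty(I)}\le\eta\Big(N+\int\varphi z_y^2\Big)+C_\eta\int\varphi z^2 .$$

Estimating $\mathcal E$ by (3.4) and (2.1), we arrive at

$$N'+c\Big(N+\int\varphi z_y^2\Big)\le C\int\varphi z^2 .$$

This gives (3.2). Also $z^2\le\eta|z|^\gamma+C_\eta e$, so (2.1) gives $\int\varphi z^2\le\eta\int\varphi z_y^2+C_\eta N$. Now (3.1) follows from Gronwall's lemma. ∎

## 4. The linearized equation

Let $\varphi=e^{\alpha y}$. Let $X$ be the Hilbert space of complex functions $q$ on $\mathbb R$ that are locally $H^1$ in $I$ and satisfy

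$$\|q\|_X^2=\int_{\mathbb R}\varphi|q|^2+\int_I\varphi a|q'|^2<\infty .$$

In this section $z=aq'$ and $f=F'(U)q'$ on $I$, and both are zero outside $I$. Note that $|f|\lesssim U^\kappa\sqrt a\,|q'|$. Define

$$\mathcal Aq=q'-f-z''\ \text{ in distributions on }\mathbb R,\qquad \mathcal D=\{q\in X:\ z\in H^1(\mathbb R),\ \mathcal Aq\in X\}.$$

On $I$ we have $\mathcal Aq=Lz$, where $L=-\partial_y^2+(1-F'(U))/a$. Since $LW'=0$, the Wronskian $\omega=W'z'-W''z$ satisfies

$$\omega'=-W'Lz. \tag{4.1}$$

Let $\Lambda=U+\beta yU'=(m-1)\partial_\lambda U_\lambda|_{\lambda=1}$ and $q_1=-\int_y^\infty\Lambda$. Then $U,q_1\in\mathcal D$, and direct computation gives

$$\mathcal AU=0,\qquad \mathcal Aq_1=-(m-1)U,\qquad \int W\Lambda=\frac\vartheta{n+1}\int U^{n+1}>0. \tag{4.2}$$

**Lemma 6.** *Let $q\in\mathcal D$ and $0<\mu<\min(\frac12,p-2)$. Then $\omega(\pm\ell)=0$, $|z|+d|z'|\lesssim d^{1+\mu}$ on $I$, and $q$ is continuous on $\mathbb R$. With constants independent of $q$,*

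$$\operatorname{Re}\langle\mathcal Aq,q\rangle_X\le-c\big(\|q\|_X^2+\|z'\|_2^2\big)+C\|z\|_2^2. \tag{4.3}$$

*Proof.* By (4.1), $\omega$ has limits at $\pm\ell$. They vanish, because $\omega/d^{p-1}\in L^2(I)$ by Hardy's inequality. Hence $|\omega|\lesssim d^{p-1/2}$. Integrating $(z/W')'=\omega/W'^2$ near each edge gives the bound on $z$, and then $z'=(\omega+W''z)/W'=O(d^\mu)$.

So $z\in C^1(\mathbb R)$. Since $(q-z')'=\mathcal Aq+f\in L^2_{\rm loc}(\mathbb R)$, the function $q$ is continuous. As $q'=O(d^{\mu-1})$ on $I$, both $q'$ and $z''$ lie in $L^1_{\rm loc}(\mathbb R)$.

Elements of $X$ are $O(d^{-1/2})$ on $I$, so we may integrate by parts without boundary terms:

$$\langle\mathcal Aq,q\rangle_X=\int(q'-f-z'')\big(\varphi\bar q-(\varphi\bar z)'\big).$$

After a further integration by parts, the two terms $\pm\operatorname{Re}\int\varphi q'\bar z'$ cancel. This leaves

$$\operatorname{Re}\langle\mathcal Aq,q\rangle_X=B(z)+\operatorname{Re}\int\varphi\Big[-\alpha a|q'|^2-\frac\alpha2|q|^2+\alpha\bar qz'+f(\bar z'+\alpha\bar z-\bar q)\Big].$$

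Now use $|qz'|\le|z'|^2+|q|^2/4$ and $|f|^2\le\eta a|q'|^2+C_\eta|z|^2$. ∎

**Lemma 7.** *Let $Z=U^{n+1}$. The function*

$$\chi=U+\vartheta\,\frac{U'}Z\int_y^\ell Z$$

*is positive on $I$. Near $\ell$ we have $\chi\approx d^{p-2}$ and $\chi'=O(d^{p-3})$. Near $-\ell$ we have $\chi\approx d^{-p-1}$.*

*Proof.* The claims for $y\le0$ follow from $U'\ge0$ and $\vartheta>0$. From (1.3),

$$(1+\beta)U'^2-UU''=c_0U^{3-n},\qquad c_0=\frac{m-1}{n(n+1)} .$$

On $(0,\ell)$ put $H=\chi Z/U'=U^{n+2}/U'+\vartheta\int_y^\ell Z$. Then $H(\ell)=0$. Since $n+2-\vartheta=1+\beta$,

$$H'=c_0ZU^{3-n}/U'^2>0 .$$

Thus $H<0$, and so $\chi>0$. Near $\ell$ we have $H'\approx Z$, hence $\chi\approx d|U'|\approx d^{p-2}$. The bound on $\chi'$ follows by differentiating the definition. ∎

**Proposition 8.** *The operator $\mathcal A$ on $\mathcal D$ has no eigenvalue $\sigma\ne0$ with $\operatorname{Re}\sigma\ge0$. Its generalized kernel is $\operatorname{span}\{U,q_1\}$.*

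*Proof.* Suppose $\mathcal Aq=\sigma q$ with $\operatorname{Re}\sigma\ge0$. Outside $I$ we have $q'=\sigma q$. The weight forces $q=0$ on $[\ell,\infty)$, and by continuity $q$ is determined by its restriction to $I$.

If $\sigma=0$, then $\omega=0$, so $z$ is a multiple of $W'$ and $q$ is a multiple of $U$. By (4.1) and Lemma 6, every $\tilde q$ in the range of $\mathcal A$ satisfies $\int W'\tilde q=0$. But $\int W'(q_1+cU)=-\int W\Lambda\ne0$ for every $c$. So the Jordan chain ends at $q_1$.

From now on let $\sigma\neq0$.

*Step 1: a transformation.* For any smooth bounded function $q$ on $I$, define

$$g=q-\frac{rQ}W,\qquad Q(y)=\int_\ell^yW'q .$$

Since $r-1=1/n$,

$$g'=q'-\frac{W'}W\Big(g+\frac qn\Big). \tag{4.4}$$

Put $\rho=q/U$ and $v=nW\rho'$. Then $z=aq'=W'\rho+v$, and (4.4) gives $v=a(g'+W'g/W)$. Using $LW'=0$,

$$WLz+r\omega=-2WW''\rho'-WW'\rho''+rW'^2\rho'+WLv+r(W'v'-W''v).$$

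Substitute $\rho'=v/(nW)$, and then express $v$ through $g$:

$$Lz+\frac{r\omega}W=-v''+\frac{W'}Wv'+b_0v=-ag'''-2a'g''+b_1g'+b_2g. \tag{4.5}$$

Here $b_0,b_1,b_2$ are smooth on $I$ and independent of $q$. We identify $b_2$ and $b_1$ by two choices of $q$.

For $q=1$ we have $z=0$ and $g=-1/n$. Hence $b_2=0$.

For $q=q_1$ we have $Lz=-(m-1)U$ and $\omega=(m-1)Z/r$, so the left side of (4.5) vanishes. Also $g+q_1/n=rW^{-1}\int_\ell^yW\Lambda$, and $(n+1)\int_\ell^yW\Lambda=\beta yZ-\vartheta\int_y^\ell Z$. So (4.4) gives $g'=\chi$. Therefore $b_1=(a^2\chi')'/(a\chi)$, and (4.5) becomes

$$Lz+\frac{r\omega}W=-\frac1{a\chi}\Big(a^2\chi^2\Big(\frac{g'}\chi\Big)'\Big)' .$$

For the eigenfunction, $Lz=\sigma q$ and $\omega=-\sigma Q$, so the left side equals $\sigma g$. Set $Y_0=-g$, $Y_1=g'/\chi$ and $Y_2=-a^2\chi^2Y_1'$. Then

$$-Y_0'=\chi Y_1,\qquad -Y_1'=(a\chi)^{-2}Y_2,\qquad -Y_2'=\sigma a\chi Y_0. \tag{4.6}$$

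*Step 2: boundary values.* We have $Q(-\ell)=-\omega(-\ell)/\sigma=0$. So $g$ is bounded near $-\ell$, and $g'=O(1/d)$ by (4.4). Lemma 7 gives

$$Y_1(y)\to0\quad\text{as }y\to-\ell. \tag{4.7}$$

Near $\ell$, Lemma 6 and $q(\ell)=0$ give $q^{(j)}=O(d^{\mu-j})$ for $j=0,1,2$. The same bounds follow for $g$. Hence $Y_0$ and $Y_2=-a^2(\chi g''-\chi'g')$ vanish at $\ell$.

If $Y_0=O(d^s)$ near $\ell$ with $s>0$, then (4.6) gives $Y_2=O(d^{p+1+s})$ and $Y_1'=O(d^{1+s-p})$. When $s\le p-2$, this implies $Y_1=O(d^{s+3/2-p})$ and so $Y_0=O(d^{s+1/2})$. After finitely many steps $s>p-2$. Then $Y_1$ has a finite limit $c_*$ at $\ell$, and

$$Y_1=c_*+\sigma\mathcal KY_1,\qquad \mathcal K\zeta(y)=\int_y^\ell(a\chi)^{-2}(y_1)\int_{y_1}^\ell(a\chi)(y_2)\int_{y_2}^\ell(\chi\zeta)(y_3)\,dy_3\,dy_2\,dy_1 .$$

By Lemma 7, $|\mathcal K\zeta(y)|\le C\int_y^\ell\sup_{[y_1,\ell]}|\zeta|\,dy_1$ on compact subsets of $(-\ell,\ell]$. Thus $Y_1=c_*\sum_j\sigma^j\mathcal K^j1$.

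Let $Y^\epsilon$ solve (4.6) with $Y^\epsilon(\ell-\epsilon)=(0,c_*,0)$. Then $Y_1^\epsilon$ is given by the same series with upper limits $\ell-\epsilon$. By dominated convergence, $Y_1^\epsilon\to Y_1$ pointwise on $I$.

*Step 3: an invariant cone.* After complex conjugation we may assume $\theta:=\arg\sigma\in[0,\pi/2]$. Let

$$\mathcal C=\big\{(r_0e^{i\theta_0},r_1e^{i\theta_1},r_2e^{i\theta_2}):\ r_j\ge0,\ \ \theta_0\le\theta_1\le\theta_2\le\theta_0+\theta\big\}.$$

For $s\ge0$ consider the three shears

$$Y_0\mapsto Y_0+sY_1,\qquad Y_1\mapsto Y_1+sY_2,\qquad Y_2\mapsto Y_2+s\sigma Y_0 .$$

The new argument lies in $[\theta_0,\theta_1]$, $[\theta_1,\theta_2]$ and $[\theta_2,\theta_0+\theta]$ respectively. So each shear preserves $\mathcal C$. None of them decreases $|Y_1|$ on $\mathcal C$, because $\theta_2-\theta_1\le\pi/2$.

The coefficients $\chi$, $(a\chi)^{-2}$ and $a\chi$ are positive. By Euler's product formula, the leftward propagator of (4.6) over a compact subinterval of $I$ is a limit of products of such shears. Since $(0,c_*,0)\in\mathcal C$, we get $|Y_1^\epsilon|\ge|c_*|$ on $(-\ell,\ell-\epsilon]$. Hence $|Y_1|\ge|c_*|$ on $I$.

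By (4.7), $c_*=0$. So $Y_1=0$, $g=0$ and $v=0$. Thus $q$ is a multiple of $U$ on $I$, and $\sigma q=Lz=0$ there. Therefore $q=0$. ∎

Call $q$ a *linear solution* if $q\in L^2(0,T;X)$ and $z\in L^2(0,T;H^1(\mathbb R))$ for all $T$, and $q_t=q_y-f-z_{yy}$ in distributions on $(0,\infty)\times\mathbb R$.

**Proposition 9.** *There are $C,\nu_0>0$ with the following property. Every real linear solution lies in $C((0,\infty);X)$, and there are real $c_1,c_2$ with $|c_1|+|c_2|\le C\|q(1)\|_X$ such that*

$$\Big\|q(t)-c_1\Big(\frac{q_1}{m-1}-tU\Big)+c_2U\Big\|_X\le Ce^{-\nu_0t}\|q(1)\|_X\qquad(t\ge1).$$

*Proof.* Forward mollifications of $q$ in time take values in $\mathcal D$ and solve $q_t=\mathcal Aq$ classically in $X$. Apply (4.3) and $\|z\|_2\lesssim\|q\|_X$ to their differences. This shows that they converge in $X$, locally uniformly for $t>0$. So $q$ is continuous for $t>0$ and, in integrated form,

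$$\tfrac12\tfrac d{dt}\|q\|_X^2+c\big(\|q\|_X^2+\|z_y\|_2^2\big)\le C\|z\|_2^2\lesssim\|q\|_X^2. \tag{4.8}$$

Let $X_0$ be the set of initial values of linear solutions in $C([0,\infty);X)$. By (4.8), $X_0$ is a closed subspace of $X$, and these solutions define a strongly continuous semigroup $S(t)$ on it.

The map $K:q(0)\mapsto z\in L^2((0,1)\times I)$ is compact. Indeed, on bounded sets of data, $z$ is bounded in $L^2_tH_0^1(I)$ and $z_t$ is bounded in $L^2_tH^{-2}_{\rm loc}(I)$. The Aubin–Lions lemma applies in the interior, and Hardy's inequality controls the edges.

By (4.8), $\|S(1)q\|_X^2\le e^{-2c}\|q\|_X^2+C\|Kq\|^2$. So $S(1)$ has norm less than $1$ on a closed subspace of finite codimension. It is therefore at distance less than $1$ from a compact operator; that is, $S$ is quasi-compact.

For a quasi-compact semigroup, the space is the direct sum of two closed invariant subspaces [19, Theorem V.3.7]. One is finite-dimensional and spanned by generalized eigenvectors of the generator with $\operatorname{Re}\sigma\ge0$. On the other, the semigroup decays exponentially.

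On the finite-dimensional part, mollification over a short time is invertible. So this part lies in $\mathcal D$, and the generator equals $\mathcal A$ there. By Proposition 8 it is contained in $\operatorname{span}\{U,q_1\}$. Apply the decomposition to $q(1)\in X_0$, use (4.2), and take real parts. ∎

## 5. Proof of Theorem 2

**Lemma 10.** *Let $\alpha_k\to\alpha$, and let $u_k$ be dissipative solutions with $\limsup\int E(u_k(0))\le\int E(U)$. Suppose that $0<\varepsilon_k:=\operatorname{dist}_0(u_k(0),U)\to0$, where the distance has exponent $\alpha_k$. Define $h_k,z_k,f_k,q_k,e_k,\varphi_k$ as in Section 3.*

*Then there is a real linear solution $q$, with $\|q(t)\|_X\le Ce^{Ct}$, such that along a subsequence*

$$\varphi_k^{1/2}z_k/\varepsilon_k\to\varphi^{1/2}aq_y\mathbf 1_I\quad\text{in }L^2((0,T)\times\mathbb R)\text{ for every }T.$$

*The constant $C$ does not depend on the sequence.*

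*Proof.* By (3.1), $h_k\to0$ in $L^{n+1}(-\ell,\infty)$, uniformly for $t\le T$. By Lemma 4(i), the energy of $u_k$ on $(-\infty,-\ell)$ then tends to zero as well. So $\sup_{t\le T}\|z_k\|_r\to0$, and (2.1) and (3.1) give

$$\int_0^T\!\!\int\varphi_k|z_k|^\gamma=o(\varepsilon_k^2). \tag{5.1}$$

Also $q_k\to0$ locally uniformly, so $\Gamma(q_k)=q_k^2/2$ on any compact set for large $k$. Recall that $ah_k^2\lesssim e_k$. By (3.1) and a diagonal argument, $q_k/\varepsilon_k\rightharpoonup q$ locally in $L^2$, with $\|q(t)\|_X\le Ce^{Ct}$ for almost every $t$. Likewise $z_k/\varepsilon_k$ converges weakly, locally in $L^2_tH^1_y$, to some $z$.

Separating the cases $|h_k|\le\eta$ and $|h_k|>\eta$ in (3.3) gives

$$z_k^2\le C(U+\eta)^{n-1}e_k+C_\eta|z_k|^\gamma,\qquad |f_k|\le C(U+\eta)^\kappa\sqrt{e_k}+C_\eta|z_k|^\gamma. \tag{5.2}$$

On a compact interval $J\subset I$, Taylor's formula for small $h_k$ and (3.3) for the other values give

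$$|z_k-ah_k|\le C_Je_k,\qquad |f_k-F'(U)h_k|\le C_J(e_k+|z_k|^\gamma). \tag{5.3}$$

Consider the parts of $\varphi_k^{1/2}z_k/\varepsilon_k$ and $f_k/\varepsilon_k$ outside $J$. By (5.1) and (5.2), they tend to zero in $L^2$ and $L^1_{\rm loc}$ respectively when first $k\to\infty$ and then $J\uparrow I$. Together with (5.3), this shows that $z=aq_y\mathbf 1_I$ and that $f_k/\varepsilon_k\to F'(U)q_y\mathbf 1_I$ in distributions. So $q$ is a linear solution.

It remains to prove strong convergence on $(0,T)\times J$. By the $H^1$ bound, spatial mollification approximates $z_k/\varepsilon_k$ in $L^2$, uniformly in $k$. For a fixed mollifier, (5.3) lets us replace $z_k$ by $ah_k$ with a uniform error $o(1)$. The mollified functions $ah_k/\varepsilon_k$ are bounded together with their $y$-derivatives, and the equation bounds their time derivatives in $L^1$. They are therefore precompact in $L^2$. ∎

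Since $\Theta(U)$ is Lipschitz and $U'\in L^1$, for $\lambda,\lambda'$ near $1$ and $|\xi-\xi'|\le1$ we have

$$\operatorname{dist}_\xi\big(U_\lambda(\cdot-\xi),U_{\lambda'}(\cdot-\xi')\big)\lesssim|\lambda-\lambda'|+|\xi-\xi'|. \tag{5.4}$$

**Lemma 11.** *There are $T,A,\delta_0>0$ with the following property. Let $u$ be a dissipative solution with $\int E(u_0)\le\int E(U)+\delta_0$. Suppose $|\lambda-1|\le\delta_0$ and $\varepsilon':=\operatorname{dist}_\xi(u_0,U_\lambda(\cdot-\xi))\le\delta_0$. Then there are $\lambda',\xi'$ with $|\lambda'-\lambda|+|\xi'-\xi|\le A\varepsilon'$ and*

$$\operatorname{dist}_{\lambda't+\xi'}\big(u(t),U_{\lambda'}(\cdot-\lambda't-\xi')\big)\le\varepsilon'/2\qquad(T\le t\le2T).$$

*Proof.* The case $\varepsilon'=0$ follows from (3.1). Fix $T$ and $A$, and suppose there are counterexamples $u_k$ with $\delta_0=1/k$. Translate and rescale so that $\xi=0$ and $\lambda=1$. This replaces $\alpha$ by $\alpha_k\to\alpha$, and changes times, parameter increments and distances by factors tending to $1$.

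Take $q$ from Lemma 10 and $c_1,c_2$ from Proposition 9. Then $|c_1|+|c_2|\le C_1$. Put

$$\lambda_k=1+c_1\varepsilon_k,\qquad \xi_k=c_2\varepsilon_k,\qquad V_k=U_{\lambda_k}(x-\lambda_kt-\xi_k).$$

Since $W\in C^1_c(\mathbb R)$, uniformly on bounded time intervals

$$\frac{\Phi(V_k)-W}{\varepsilon_k}\to a\,\partial_y\Big[c_1\Big(\frac{q_1}{m-1}-tU\Big)-c_2U\Big].$$

By Lemma 10 and Proposition 9, $\varphi_k^{1/2}(\Phi(u_k)-\Phi(V_k))/\varepsilon_k$ converges in $L^2$ on bounded time strips. Its limit has spatial $L^2$ norm at most $Ce^{-\nu_0t}$.

Let $D_k(t)=\operatorname{dist}_{\lambda_kt+\xi_k}(u_k(t),V_k(t))$. By (5.4), $D_k(0)\le C\varepsilon_k$. Now (3.2), applied with $V_k$, gives

$$\limsup_{k\to\infty}\ \sup_{T/2\le t\le3T}D_k(t)/\varepsilon_k\le C_2e^{-\nu_1T}.$$

The constants $C_1,C_2,\nu_1>0$ do not depend on $T$, $A$ or the sequence. Choosing $A=2C_1$ and $T$ with $C_2e^{-\nu_1T}\le1/4$ gives a contradiction. ∎

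**Proof of Theorem 2.** For $s\in\mathcal G$, the shifted function $u(s+\cdot)$ is a dissipative solution, with energy at most $\int E(u_0)$. Choose $t_0=0$ and $t_{j+1}\in\mathcal G\cap[t_j+T,t_j+2T]$.

If $(1+2A)\delta\le\delta_0$, we can apply Lemma 11 successively at $t_0,t_1,\dots$. We obtain affine functions $x_j(t)$ of slope $\lambda_j$, with $x_0(t)=t$, such that

$$\operatorname{dist}_{x_j(t_j)}\big(u(t_j),U_{\lambda_j}(\cdot-x_j(t_j))\big)\le2^{-j}\varepsilon,$$

$$|\lambda_{j+1}-\lambda_j|+|x_{j+1}(t_j)-x_j(t_j)|\le A2^{-j}\varepsilon .$$

So $x_j(t)$ converges to some $\lambda_+t+\xi_+$, and

$$|\lambda_j-\lambda_+|+|x_j(t_j)-\lambda_+t_j-\xi_+|\le\sum_{i\ge j}A2^{-i}\varepsilon\big(1+2T(i-j)\big)\lesssim2^{-j}\varepsilon .$$

By (5.4), the distance from $u(t_j)$ to $V_+(t_j)$ is $O(2^{-j}\varepsilon)$. Estimate (3.1) extends this bound to $[t_j,t_{j+1}]$. This proves the exponential decay, with $\nu=(\log2)/(2T)$.

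Let $\Omega_t$ be the half-line to the left of the support of $V_+(t)$. Outside $\Omega_t$, the decay estimate bounds $\int|u-V_+|^{n+1}$ by $C\varepsilon^2$. On $\Omega_t$, Lemma 4(i) and the convexity of $E$ give

$$\int_{\Omega_t}E(u)\le\int E(u_0)-\int E(V_+)-\int\Phi(V_+)(u-V_+)\le C\varepsilon .$$

In the last step we used $\int V_+^{n-1}(u-V_+)^2\lesssim\varepsilon^2$. ∎

## 6. Proof of Theorem 3

For $u_0=U+\tau\psi$, Theorem 2 applies with $\varepsilon\lesssim\tau$. We first show that $\lambda_+-1=o(\tau)$ as $\tau\to0$, uniformly over all dissipative solutions with this datum.

Use the notation of Section 3, and fix $t>0$. Testing the equation with $W(x-t)$ gives

$$\frac d{dt}\int Wh=\int(P-R_1).$$

By (3.4), (2.1) and (3.1), $\int_0^t\!\int|R_1|=O(\tau^2)$. Next, $P=U'(z-ah)$. On a compact interval $J\subset I$, (5.3) shows that $P$ contributes $O(\tau^2)$. On $I\setminus J$, the bound $|P|\lesssim|U'||z|$ shows that it contributes at most $C_t\,\tau\int_{I\setminus J}|U'|$. Since $\int W\psi=0$, we conclude that $\int Wh(t)=o(\tau)$.

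On the other hand, write $h=(u-V_+)+(V_+-U)$. At the fixed time $t$ we have $W=\Phi(V_+)+O(\tau)$, and $\int WU'=0$. So Theorem 2 gives

$$\Big|\int Wh(t)-\frac{\lambda_+-1}{m-1}\int W\Lambda\Big|\le C\tau e^{-\nu t}+o(\tau),$$

with $C$ independent of $t$. By (4.2), $\limsup_{\tau\to0}|\lambda_+-1|/\tau\le Ce^{-\nu t}$ for every $t$. This proves the claim. Consequently $\int U_{\lambda_+}=\int U+o(\tau)$.

Suppose now that $u\ge0$. Test (1.1) with $\zeta(x/R)$, where $\zeta$ is a standard cutoff. We have $|u|^m+|u|^n\le\eta(1+|w|^\gamma)+C_\eta E(u)$, and $\int_0^t\!\int_J|w|^\gamma$ is bounded uniformly over unit intervals $J$. So the flux terms vanish as $R\to\infty$, and $\int u(t)=\int U+\tau\int\psi$ for all $t$.

Integrating $u(t)$ over the support of $V_+(t)$ and letting $t\to\infty$ gives

$$\int U_{\lambda_+}\le\int U+\tau\int\psi .$$

Since $\int\psi<0$, this is impossible for small $\tau$. ∎
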